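\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp form of Tartakowsky's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a positive definite integral quadratic form in $k$ variables with determinant $D$. We show that a locally (primitively) represented integer $n$ is (primitively) represented by $f$ as soon as $n\gg_k D$ if $k\geq 6$, and as soon as $n\gg_\ep D^{1+\ep}$ if $k=5$. The exponent $1$ is best possible; it was previously known for $k\geq 10$, by work of Watson from 1960. For primitive representations by quaternary forms we obtain the threshold $D^{2+\ep}$ in general, and $D^{5/3+\ep}$ if $D$ is squarefree or prime to $n$. The proofs rest on a bound for the error term in the asymptotic formula for the number of representations which does not depend on the form.
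\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}
Let $f$ be a positive definite quadratic form in $k$ variables with integer coefficients, and let $D$ be the determinant of its Hessian matrix. A positive integer $n$ is \textit{locally (primitively) represented} by $f$ if it is (primitively) represented by $f$ over $\Z_p$ for every prime $p$. In 1929, Tartakowsky \cite{T} proved that for $k\geq5$ all sufficiently large locally represented integers are represented over $\Z$. For primitive representations the same is true for $k\geq 4$ (see \cite{Kl}, \cite{RP} and \cite[Theorem 1.6, page 204]{Ca}). These theorems underlie the study of universal and almost universal forms. For instance, Earnest and Gunawardana \cite{EG} combine them with local computations to show that a form in five or more variables which represents all large integers also represents all large integers primitively.

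The basic quantitative question is how large $n$ has to be. Watson \cite[\S7.7]{W2} observed that for odd $n$ and $k\geq5$ the form
\begin{equation}\label{example}
2(X_1^2+\cdots+X_{k-1}^2)+(n+2)X_k^2
\end{equation}
represents $n$ locally (indeed primitively) but not globally. So the threshold is at least a constant multiple of $D$. In \cite{W1} he proved that $n\gg_k D$ suffices when $k\geq10$, and that $n\gg D^{5/(k-4)+1/k}$ suffices when $5\leq k\leq 9$. Hsia and Icaza \cite{HI} lowered the exponent for $k=5,6$, and Browning and Dietmann \cite{BD} did so for $k=7,8,9$. As tabulated in \cite{BD}, the resulting exponents are
\[
\begin{array}{c|cccccc}
k&5&6&7&8&9&\geq 10\\ \hline
\text{exponent of }D&3.4&2.33\ldots&1.75\ldots&1.34\ldots&1.08\ldots&1
\end{array}
\]
and we know of no better ones that hold for all forms and all locally represented integers. For recent work over number fields, see \cite{KMVY}.

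For quaternary forms of level $N$, Schulze-Pillot \cite{SP} showed that locally primitively represented integers $n\gg N^{14+\ep}$ are represented. Rouse \cite{R2} obtained bounds in $N$ and $D$ which, in terms of $D$ alone, read $D^{5+\ep}$ in general and $D^{3+\ep}$ for $n$ prime to $D$. When $D$ is a fundamental discriminant he obtained $D^{2+\ep}$, with an ineffective constant \cite{R1}. These results come from estimates for the Petersson norm of the cuspidal part of the theta series, an approach developed also by Blomer \cite{Bl}, Waibel \cite{Wa}, and Rouse and Thompson \cite{RT}. To our knowledge no exponent below $2$ has been obtained, even for the class of forms of prime determinant.

\subsection{Statement of main results}
Our first theorem determines the correct exponent for every $k\geq5$. All constants in this paper are effective.

\begin{theorem}\label{T1}
Let $k\geq5$ and $\ep>0$. There are constants $C_k$ and $C_\ep$, independent of $f$, with the following property. Suppose that
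\[
n\geq C_kD\quad(k\geq6),\qquad\text{or}\qquad n\geq C_\ep D^{1+\ep}\quad(k=5).
\]
If $n$ is locally (primitively) represented by $f$, then $n$ is (primitively) represented by $f$.
\end{theorem}

\noindent By (\ref{example}), this is best possible apart from the constant and, when $k=5$, the $\ep$. We do not know whether that $\ep$ can be removed. For quaternary forms we prove the following, with no claim that the exponents are optimal.

\begin{theorem}\label{T2}
Let $k=4$, and let $P$ be the product of the primes $p$ with $p\mid n$ and $p^2\mid D$. For each $\ep>0$ there is a constant $C_\ep$ such that the following hold whenever $n\geq C_\ep D^{5/3+\ep}P^{2/3}$, and in particular whenever $n\geq C_\ep D^{2+\ep}$.

i) If $n$ is locally primitively represented by $f$, then $n$ is primitively represented by $f$.

ii) If $n$ is locally represented by $f$, and primitively so at each prime where $f$ is anisotropic, then $n$ is represented by $f$.
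\end{theorem}

\noindent Let $r(f,n)$ be the number of representations of $n$ by $f$, and let $r(\gen f,n)$ be Siegel's weighted average of this number over the genus. The main analytic fact is that their difference can be bounded without any reference to $f$.

\begin{theorem}\label{T3}
With implied constants depending only on $k$ and $\ep$, for all $f$ and all $n\geq1$,
\[
r(f,n)-r(\gen f,n)\ll
\begin{cases}
n^{3/4+\ep}&\text{if }k=4,\\
n^{1+\ep}&\text{if }k=5,\\
n^{(k-3)/2}&\text{if }k\geq6.
\end{cases}
\]
Moreover, if $k\geq6$ and $n\geq D$, then $r(f,n)=r(\gen f,n)\bigl(1+O_k(\sqrt{D/n}\,)\bigr)$.
\end{theorem}

\noindent For $k\geq5$ the exponent $(k-3)/2$ cannot be lowered. To see this, fix an odd $n$ and let $\ell\to\infty$ through primes in $f=X_1^2+\cdots+X_{k-1}^2+\ell X_k^2$. Then $r(f,n)\gg n^{(k-3)/2}$, while $r(\gen f,n)\to0$.

Finally, we obtain a quantitative form of the theorem of Earnest and Gunawardana. It is sharp in the same sense as Theorem~\ref{T1}, since (\ref{example}) represents all large integers.

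\begin{corollary}\label{C}
Suppose that $f$ represents all but finitely many positive integers. Then $f$ primitively represents every $n\geq C_kD$ if $k\geq6$, and every $n\geq C_\ep D^{1+\ep}$ if $k=5$.
\end{corollary}

\subsection{Organization}
Section 2 fixes notation and expresses the error term as the inner product of a vector valued theta series with a Poincar\'e series. In Section 3 we estimate the exponential sums that occur, and count the short vectors of the dual lattice on which they are supported. The key point is that the dependence on the lattice in these two estimates cancels exactly. Section 4 bounds the error term. For $k=4$ we gain more by cutting the fundamental domain in two, using Weil's bound near the cusp and Deligne's bound on the rest. The main term is treated in Section 5, and the theorems are deduced in Section 6.

\section{Preliminaries}

\subsection{Notation and terminology for lattices}
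From now on we work with lattices. Throughout, $L$ is a $\Z$-lattice of rank $k\geq4$ with a positive definite quadratic map $Q:L\to\Z$, and $\kappa=k/2$. We put $B(x,y)=Q(x+y)-Q(x)-Q(y)$, so that $B(x,x)=2Q(x)$. Determinants and the dual lattice $L^\#$ are taken with respect to $B$. The group $A=L^\#/L$ has order $D=\det L$, and we write
\[
A\cong\Z/\delta_1\Z\oplus\cdots\oplus\Z/\delta_k\Z,\qquad \delta_1\mid\delta_2\mid\cdots\mid\delta_k,\qquad \delta_i=\delta_i(L).
\]
Thus $p\mid\delta_i$ if and only if $B$ has rank less than $i$ on $L/pL$. The number of primitive representations of $n$ by $L$ is $r^*(L,n)$, and
\[
E(L,n)=r(L,n)-r(\gen L,n).
\]
This difference is unchanged when $Q$ and $n$ are multiplied by the same number.

As usual $e(t)=e^{2\pi it}$, $\tau$ is the divisor function and $\mu$ is the M\"obius function. Implied constants depend at most on $k$ and on $\ep>0$, which is arbitrarily small and may change from line to line.

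\subsection{Siegel's formula}
Normalize Haar measure by $\operatorname{vol}(L_p)=1$. For a compact open set $\Omega\subseteq L_p$, put
\[
\alpha_p(\Omega)=\lim_{j\to\infty}p^j\operatorname{vol}\{x\in\Omega: Q(x)\equiv n\ (\mathrm{mod}\ p^j)\}.
\]
Siegel's formula \cite{Si}, applied to a sublattice $L'$ of finite index in $L$, reads
\begin{equation}\label{siegel}
r(\gen L',n)=\frac{(2\pi)^\kappa n^{\kappa-1}}{\Gamma(\kappa)\sqrt D}\prod_p\alpha_p(L'_p).
\end{equation}
Siegel also showed that the theta series of the genus is an Eisenstein series, and that it differs from the theta series of $L$ by a cusp form. Hence $\sum_nE(L,n)e(nz)$ is the orthogonal projection of the theta series of $L$ onto the cusp forms.

\subsection{Theta series and Poincar\'e series}
A reference for this subsection is \cite[\S\S1.1--1.2]{Br}. Give $\C[A]$ the inner product $(\ ,\ )$ for which its standard basis $\fe_\gamma$ is orthonormal, and write $z=u+iv$. The series
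\[
\Theta=\sum_{\gamma\in A}\theta_\gamma\fe_\gamma,\qquad \theta_\gamma(z)=\sum_{y\in\gamma}e(Q(y)z),
\]
is a modular form of weight $\kappa$ for the Weil representation $\rho$. This is a unitary representation of $\SL_2(\Z)$ on $\C[A]$, or of its metaplectic cover if $k$ is odd. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c>0$ and $y\in L^\#$, Shintani's formula gives
\[
(\rho(g)\fe_{y+L},\fe_0)=\frac{G(a,c;y)\,e(dQ(y)/c)}{(ic)^{\kappa}\sqrt D},\qquad
G(a,c;y)=\sum_{x\in L/cL}e\Bigl(\frac{aQ(x)+B(x,y)}c\Bigr).
\]

Let $S_\kappa(\rho)$ be the space of cusp forms, and write $F=\sum a_F(\gamma,m)e(mz)\fe_\gamma$ for its elements; here $m>0$ and $m\equiv Q(\gamma)$ modulo $1$. The Petersson product is $\langle F,F'\rangle=\int_\calF(F,F')v^{\kappa-2}\,du\,dv$, where $\calF$ is the standard fundamental domain of $\SL_2(\Z)$.

Fix $n\geq1$. The Poincar\'e series
\[
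\Pi(z)=e(nz)\fe_0+\sum_{c>0,\ (c,d)=1}(cz+d)^{-\kappa}e(n\,gz)\rho(g)^{-1}\fe_0
\]
lies in $S_\kappa(\rho)$ and satisfies
\begin{equation}\label{reproduce}
\langle F,\Pi\rangle=\Gamma(\kappa-1)(4\pi n)^{1-\kappa}a_F(0,n)\qquad(F\in S_\kappa(\rho)).
\end{equation}
Its Fourier coefficients are
\[
a_\Pi(y+L,m)=\mathbf 1_{y\in L,\,m=n}+\frac{2\pi}{\sqrt D}\Bigl(\frac mn\Bigr)^{\frac{\kappa-1}2}\sum_{c\geq1}\frac{\overline{S_c(y,m)}}{c^{\kappa+1}}J_{\kappa-1}\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr),
\]
where, with $\bar a$ the inverse of $a$ modulo $c$,
\[
S_c(y,m)=\sum_{a\in(\Z/c\Z)^\times}G(a,c;y)\,e\Bigl(\frac{-na+(Q(y)-m)\bar a}c\Bigr).
\]
When $\kappa=2$, the series $\Pi$ is summed with Hecke's convergence factor and the same formulas hold. Indeed $\rho$ is then trivial on a principal congruence subgroup, so the components of $\Pi$ are linear combinations of the classical series of \cite[\S5.7]{Ra}.

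Put $\phi(t)=\min(1,t^{(1-k)/4})$. The standard bounds for Bessel functions give $J_{\kappa-1}(4\pi\sqrt t)\ll t^{(\kappa-1)/2}\phi(t)$, and therefore
\begin{equation}\label{coeff}
a_\Pi(y+L,m)\ll\mathbf 1_{y\in L,\,m=n}+m^{\kappa-1}\sum_{c\geq1}\frac{|S_c(y,m)|}{c^k\sqrt D}\,\phi\Bigl(\frac{mn}{c^2}\Bigr).
\end{equation}

Let $F$ be the orthogonal projection of $\Theta$ onto $S_\kappa(\rho)$. If $h$ is a scalar cusp form on a sufficiently small congruence subgroup, then the trace of $h\fe_0$ lies in $S_\kappa(\rho)$, so $h$ is orthogonal to the $0$-component of $\Theta-F$. Hence $a_F(0,n)=E(L,n)$, and (\ref{reproduce}) gives
\begin{equation}\label{inner}
E(L,n)=\frac{(4\pi n)^{\kappa-1}}{\Gamma(\kappa-1)}\langle\Theta,\Pi\rangle.
\end{equation}

\section{Short vectors and exponential sums}

\begin{lemma}\label{count}
Let $\Lambda$ be a lattice with $L\subseteq\Lambda\subseteq L^\#$, and let $R>0$. If the vectors $y\in\Lambda$ with $0<Q(y)\leq R$ span a space of dimension $j\geq1$, then their number is $\ll[\Lambda:L]^{1/2}R^{j/2}$.
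\end{lemma}

\begin{proof}
Let $\Lambda'$ be the lattice generated by these vectors. Its Voronoi cell has diameter $\ll R^{1/2}$, so a comparison of volumes shows that their number is $\ll R^{j/2}(\det\Lambda')^{-1/2}$. Let $\{x_i\}$ be a basis of $L\cap\Lambda'$ and $\{y_l\}$ a basis of $\Lambda'$. The matrix $(B(x_i,y_l))$ is integral, and its determinant is $\pm[\Lambda':L\cap\Lambda']\det\Lambda'\neq0$. Hence $\det\Lambda'\geq[\Lambda:L]^{-1}$.
\end{proof}

For $c\geq1$, write $c=c_2c'$ with $c_2$ a power of $2$ and $c'$ odd. Put
\[
\Lambda_c=\{y\in L^\#:2y\in L+cL^\#\},\qquad H_c=|cA|^{1/2}.
\]
Then $L\subseteq\Lambda_c$ and $[\Lambda_c:L]\leq2^kH_c^2$. Let $t_c$ be the exponent of the group $cA$. Since $2t_c\Lambda_c\subseteq L$, the number
\[
\nu_c(y)=8t_cQ(y)
\]
is an integer for $y\in\Lambda_c$. Finally, put $w(c)=\tau(c)c_2^{1/2}(c',n)^{1/2}$. Sorting the integers $c$ by the values of $c_2$ and $(c',n)$ gives
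\begin{equation}\label{waverage}
\sum_{c\leq C}w(c)\ll C(Cn)^\ep\qquad(C\geq1).
\end{equation}
The facts about the size and support of $G(a,c;y)$ in the next proof are well known; compare \cite{Sch} and \cite[\S4]{R2}.

\begin{lemma}\label{kloosterman}
We have $S_c(y,m)=0$ unless $y\in\Lambda_c$, and in that case
\[
\frac{|S_c(y,m)|}{c^k\sqrt D}\leq H_c^{-1}c^{(1-k)/2}\,\tau(c)\,c_2^{1/2}(c',n)^{1/2}.
\]
If $m=Q(y)$, then $(c',n)$ may be replaced by $(c',n,\nu_c(y))$.
\end{lemma}

\begin{proof}
Squaring out gives
\[
|G(a,c;y)|^2=c^k\sum_{x\in(L\cap cL^\#)/cL}e\Bigl(\frac{aQ(x)+B(x,y)}c\Bigr).
\]
The group $(L\cap cL^\#)/cL$ is isomorphic to the $c$-torsion subgroup $A[c]$, and the summand is a character of it. So $|G(a,c;y)|\leq c^\kappa|A[c]|^{1/2}$. If $G(a,c;y)\neq0$, then the square $x\mapsto e(2B(x,y)/c)$ of this character is trivial. This means that $2y/c\in(L\cap cL^\#)^\#=L^\#+c^{-1}L$, that is, $y\in\Lambda_c$.

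Now write $2y=x+cy'$ with $x\in L$ and $y'\in L^\#$. We have $G(a,c;y)=G(ac',c_2;y)G(ac_2,c';y)$, and $S_c(y,m)$ factors accordingly into a sum modulo $c_2$ and a sum modulo $c'$. The first is trivially at most $c_2^{\kappa+1}|A[c_2]|^{1/2}$ in absolute value. For $b$ prime to $c'$, completing the square and diagonalizing $Q$ modulo $c'$ gives
\[
G(b,c';y)=e\bigl(-\overline{4b}\,Q(x)/c'\bigr)\chi(b)\,G(1,c';0),
\]
where $\chi$ is a real character modulo $c'$. So the second sum is
\[
\pm G(1,c';0)\sum_{a\in(\Z/c'\Z)^\times}\chi(a)\,e\Bigl(\frac{\bar c_2(-na+l\bar a)}{c'}\Bigr),\qquad l=Q(y)-m-\bar4Q(x).
\]
By the estimates of Weil and Sali\'e (see \cite[Chapters 11 and 12]{IK}), the sum over $a$ is at most $\tau(c')c'^{1/2}(c',n,l)^{1/2}$ in absolute value. Since $|A[c_2]|\,|A[c']|=|A[c]|=D/H_c^2$, the first bound follows.

If $m=Q(y)$, then $(c',l)=(c',Q(x))$. As $t_ccy'\in L$, we have
\[
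\nu_c(y)=2t_cQ(x)+2t_ccB(x,y')+cB(t_ccy',y')\equiv2t_cQ(x)\pmod c.
\]
Hence $(c',l)$ divides $\nu_c(y)$.
\end{proof}

\begin{lemma}\label{weighted}
Let $W_c(R)$ be the sum of $(c',n,\nu_c(y))^{1/2}$ over the $y\in\Lambda_c$ with $0<Q(y)\leq R$. Then

i) $H_c^{-1}W_c(R)\ll(c',n)^{1/2}R^{1/2}(1+R)^\kappa$;

ii) $H_c^{-1}W_c(R)\ll\tau(c)(c/\delta_{k-1})^{1/4}R^{1/2}+(c',n)^{1/2}R(1+R)^\kappa$.
\end{lemma}

\begin{proof}
Lemma~\ref{count} gives $i)$, and it gives $ii)$ unless the vectors in question span a line. In that case they are the vectors $jy_1$ with $0<|j|\leq J=(8t_cR/\nu_c(y_1))^{1/2}$, for some $y_1\in\Lambda_c$. Since $(c,j^2\nu_c(y_1))\leq(c,j)^2\nu_c(y_1)$, we get
\[
W_c(R)\leq2\nu_c(y_1)^{1/2}\sum_{1\leq j\leq J}(c,j)\leq2\tau(c)(8t_cR)^{1/2}.
\]
It remains to note that
\[
\frac{t_c}{H_c^2}=\prod_{i<k}\frac{(c,\delta_i)}{\delta_i}\leq\min\Bigl(1,\frac c{\delta_{k-1}}\Bigr)\leq\Bigl(\frac c{\delta_{k-1}}\Bigr)^{1/2}.\qedhere
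\]
\end{proof}

\section{The error term}

\subsection{Estimates near the cusp}
For $Y\geq\sqrt3/2$, put
\[
I(Y)=n^{\kappa-1}\int_{z\in\calF,\ v\geq Y}|(\Theta(z),\Pi(z))|\,v^{\kappa-2}\,du\,dv.
\]
By (\ref{inner}) we have $E(L,n)\ll I(\sqrt3/2)$.

\begin{proposition}\label{cusp}
For $Y\geq\sqrt3/2$,
\[
I(Y)\ll
\begin{cases}
n^{3/4+\ep}Y^{-1/4}&\text{if }k=4,\\
n^{1+\ep}&\text{if }k=5,\\
n^{(k-3)/2}\bigl(\delta_{k-1}^{-1/4}+n^{-1/5}\bigr)&\text{if }k\geq6.
\end{cases}
\]
\end{proposition}

\begin{proof}
For $t>0$ we have $\int_Y^\infty e^{-2\pi tv}v^{\kappa-2}\,dv\ll t^{1-\kappa}e^{-tY}$. Inserting both Fourier expansions, we obtain
\[
I(Y)\ll n^{\kappa-1}\sum_{y\in L^\#}\ \sum_{\substack{m>0\\ m-Q(y)\in\Z}}\frac{|a_\Pi(y+L,m)|}{(Q(y)+m)^{\kappa-1}}\,e^{-(Q(y)+m)Y}.
\]
We apply (\ref{coeff}). Its first term contributes $\ll e^{-nY}\sum_{y\in L}e^{-Q(y)Y}\ll e^{-nY}$, which is acceptable. Write the contribution of its second term as $n^{\kappa-1}(\Sigma_1+\Sigma_2)$, where $\Sigma_1$ comes from the pairs with $m=Q(y)$ and $\Sigma_2$ from the others.

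In $\Sigma_2$ we have $Q(y)+m\geq1$. Also $m^{\kappa-1}\phi(mt)\leq(1+m)^{\kappa-1}\phi(t)$, because $\kappa-1\geq(k-1)/4$. Lemma~\ref{count} gives $\sum_{y\in\Lambda_c}e^{-Q(y)Y/2}\ll H_c$. So, by Lemma~\ref{kloosterman} and (\ref{waverage}),
\[
\Sigma_2\ll e^{-Y/2}\sum_cc^{(1-k)/2}w(c)\phi(n/c^2)\ll e^{-Y/2}n^{(3-k)/4+\ep}.
\]
Thus $n^{\kappa-1}\Sigma_2\ll e^{-Y/2}n^{(k-1)/4+\ep}$, which is acceptable in all three cases.

In $\Sigma_1$ we have $y\neq0$. Let $R$ run through the numbers $2^j$ with $j\in\Z$, and group together the $y$ with $R<Q(y)\leq2R$. By the last part of Lemma~\ref{kloosterman},
\[
\Sigma_1\ll\sum_cc^{(1-k)/2}\tau(c)c_2^{1/2}\sum_RH_c^{-1}W_c(2R)\,\phi(nR/c^2)\,e^{-RY}.
\]
For fixed $\eta$ with $0<\eta<(k-1)/4$, summing geometric series gives
\begin{equation}\label{dyadic}
\sum_RR^\eta(1+R)^\kappa\phi(nR/c^2)e^{-RY}\ll\min(c^2/n,\,1/Y)^\eta.
\end{equation}
By Lemma~\ref{weighted}$(i)$ and (\ref{dyadic}) with $\eta=1/2$,
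\[
\Sigma_1\ll\sum_cc^{(1-k)/2}w(c)\min(cn^{-1/2},Y^{-1/2}).
\]
Split this sum at $c=(n/Y)^{1/2}$ and use (\ref{waverage}). The result is $\ll n^{-1/4+\ep}Y^{-1/4}$ if $k=4$, and $\ll n^{-1/2+\ep}$ if $k=5$. This settles these two cases.

If $k\geq6$, then (\ref{dyadic}) also holds with $\eta=1$, and Lemma~\ref{weighted}$(ii)$ gives
\[
\Sigma_1\ll n^{-1/2}\delta_{k-1}^{-1/4}\sum_cc^{-5/4}\tau(c)^2c_2^{1/2}+\sum_cc^{-5/2}w(c)\min(c^2/n,1).
\]
The first series converges, and the second is $\ll n^{-3/4+\ep}$ by (\ref{waverage}). Multiplying by $n^{\kappa-1}$ completes the proof.
\end{proof}

\subsection{Cusp forms of weight two}
For $\varphi\in S_2(\Gamma_0(M),\chi)$, let $a_\varphi(m)$ be its Fourier coefficients, and put $\|\varphi\|_M^2=\int_{\Gamma_0(M)\backslash\mathbb H}|\varphi|^2\,du\,dv$. Estimates like the following are usually derived from an explicit orthogonal basis (see \cite{SPY}). We include a short proof, since we need the bound for all $n$.

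\begin{lemma}\label{scalar}
For $\varphi\in S_2(\Gamma_0(M),\chi)$ and $n\geq1$, we have $a_\varphi(n)\ll n^{1/2}(nM)^\ep\|\varphi\|_M$.
\end{lemma}

\begin{proof}
By the theory of newforms, $\varphi$ is an orthogonal sum of forms
\[
\varphi_h(z)=\sum_{d\mid M/M_h}x(d)\,d^{1/2}h(dz),
\]
where $h$ runs through normalized newforms of levels $M_h\mid M$, and the numbers $x(d)$ depend on $h$. Fix $h$, and write $a_h(m)=m^{1/2}\lambda(m)$ and $a_{\varphi_h}(m)=m^{1/2}b(m)$. Then $b$ is the Dirichlet convolution $x*\lambda$. By Deligne's bound, both $\lambda$ and its convolution inverse $\lambda^{-1}$ are bounded by $\tau$.

If $l\mid M^\infty$ and $(m,M)=1$, then $b(lm)=b(l)\lambda(m)$. Comparing the residues of the Rankin--Selberg series of $\varphi_h$ and $h$ therefore gives
\[
\sum_{l\mid M^\infty}\frac{|b(l)|^2}l=\frac{\|\varphi_h\|_M^2}{\|h\|_M^2}\sum_{l\mid M^\infty}\frac{|\lambda(l)|^2}l\ll M^\ep\,\frac{M_h}M\cdot\frac{\|\varphi_h\|_M^2}{\|h\|_{M_h}^2}.
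\]
So $b(l)\ll M^\ep\|\varphi_h\|_M/\|h\|_{M_h}$ for $l\mid M/M_h$. The same bound follows for $x=b*\lambda^{-1}$, and then $b(n)\ll(nM)^\ep\|\varphi_h\|_M/\|h\|_{M_h}$. By Cauchy's inequality,
\[
|a_\varphi(n)|^2\ll n(nM)^\ep\|\varphi\|_M^2\sum_h\|h\|_{M_h}^{-2}.
\]

For $M'\mid M$, let $\psi=\sum h/\|h\|_{M'}^2$, summed over those $h$ with $M_h=M'$. Then $\|\psi\|_{M'}^2=a_\psi(1)=\sum\|h\|_{M'}^{-2}$. Integrating $|\psi|^2$ over the region $|u|\leq1/2$, $v\geq1$ shows that $|a_\psi(1)|^2\ll\|\psi\|_{M'}^2$. Hence each level $M'$ contributes $O(1)$ to the sum over $h$, and the lemma follows.
\end{proof}

\begin{lemma}\label{norm}
If $k=4$, then $n\langle\Pi,\Pi\rangle^{1/2}\ll n^{1/2}(nD)^\ep$.
\end{lemma}

\begin{proof}
By (\ref{reproduce}), it suffices to prove that $a_F(0,n)\ll n^{1/2}(nD)^\ep$ for $F\in S_2(\rho)$ with $\langle F,F\rangle=1$. Let $N$ be the level of $L$, a divisor of $2D$. Then $\rho$ factors through $\SL_2(\Z/N\Z)$, the line $\C\fe_0$ is stable under $\Gamma_0(N)$, and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ fixes $\fe_0$ (see \cite{Sch}). For $M\mid N$, let $U_M$ be the sum of the irreducible subrepresentations on which $T$ has order exactly $M$. Then $\C[A]$ is the orthogonal sum of the $U_M$.

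We need two standard facts about an irreducible constituent $\pi$ of $U_M$. First, $\Gamma(M)$ acts trivially on $\pi$, because the normal closure of $T^M$ in $\SL_2(\Z/N\Z)$ is the kernel of reduction modulo $M$ (Fricke and Wohlfahrt \cite{Wo}). Second, $\dim\pi\gg M^{1-\ep}$. Indeed, $\pi$ is a tensor product of representations of the groups $\SL_2(\Z/p^j\Z)$ with $p^j\,\|\,N$, so $\pi(T)$ has an eigenvalue $\zeta$ of order exactly $M$. For $a$ prime to $N$, the element $T$ is conjugate to $T^{a^2}$, so all the numbers $\zeta^{a^2}$ are eigenvalues too.

Let $\xi_M$ be the projection of $\fe_0$ onto $U_M$, and put $\varphi_M=(F,\xi_M)$. The $0$-component of $F$ is $\sum_{M\mid N}\varphi_M$. The vector $\xi_M$ is fixed by $T$ and $\Gamma(M)$, and $\C\xi_M$ is stable under $\Gamma_0(N)\Gamma(M)=\Gamma_0(M)$. So $\varphi_M\in S_2(\Gamma_0(M),\chi)$ for some $\chi$. By Schur orthogonality, the mean of $|(\rho(g)F(z),\xi_M)|^2$ over $g\in\SL_2(\Z/N\Z)$ is $\ll M^{\ep-1}(F(z),F(z))$. Hence
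\[
\|\varphi_M\|_M^2=\sum_{g\in\Gamma_0(M)\backslash\SL_2(\Z)}\int_\calF|(\rho(g)F(z),\xi_M)|^2\,du\,dv\ll M^\ep.
\]
Now apply Lemma~\ref{scalar} to each $\varphi_M$.
\end{proof}

\subsection{Quaternary lattices}
Let $m^\#$ be the least nonzero value of $Q$ on $L^\#$. Since $\delta_4L^\#\subseteq L$, we have $m^\#\geq1/(2\delta_4)$. A term $1/m^\#$, which can be as large as $D$, appears in the norm estimate of Rouse and Thompson \cite{RT}. Truncation at height $Y$ replaces it by $(Y/m^\#)^{1/2}$.

\begin{proposition}\label{quaternary}
If $k=4$ and $Y\geq1$, then
\[
E(L,n)\ll(nDY)^\ep\Bigl(n^{3/4}Y^{-1/4}+n^{1/2}\bigl(Y^{1/2}+(Y/m^\#)^{1/4}+D^{1/4}\bigr)\Bigr).
\]
\end{proposition}

\begin{proof}
In (\ref{inner}), the part of $\calF$ with $v\geq Y$ contributes $\ll n^{3/4+\ep}Y^{-1/4}$, by Proposition~\ref{cusp}.

Distinct points $y,y'$ of a coset $\gamma$ satisfy $Q(y-y')\geq1$, so $\theta_\gamma(z)\ll1$ on $\calF$. The number of $y\in L^\#$ with $Q(y)\leq R$ is $\ll1+(R/m^\#)^{1/2}$ if these vectors lie on a line. Otherwise it is $\ll D^{1/2}R(1+R)$, by Lemma~\ref{count}. So on $\calF$ we have
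\[
(\Theta,\Theta)\ll\sum_\gamma|\theta_\gamma|\leq\sum_{y\in L^\#}e^{-2\pi Q(y)v}\ll1+(m^\#v)^{-1/2}+D^{1/2}v^{-1}.
\]
The integral of $(\Theta,\Theta)$ over the part of $\calF$ with $v<Y$ is therefore $\ll Y+(Y/m^\#)^{1/2}+D^{1/2}\log2Y$. Cauchy's inequality and Lemma~\ref{norm} complete the proof.
\end{proof}

\section{The main term}

The local densities of $L$ can be very small. We remove this difficulty by Watson's transformations \cite{W3}; related reductions are used in \cite{W1}, \cite{BD} and \cite{Ha}. We treat two cases together. In the \textit{ordinary case}, $n$ is assumed to be locally represented by $L$. In the \textit{primitive case}, it is assumed to be locally primitively represented.

\subsection{Watson transformations}
Fix a prime $p$, and put $M_j=\{x\in L_p:p^j\mid Q(x)\}$ for $j\geq0$. Suppose that $M_j$ is a lattice, as it is for $j=0$. Then $p^{-j}Q$ induces a quadratic form $\bar Q$ on $V_j=M_j/pM_j$, with bilinear form $\bar B$. Its radical is the subspace
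\[
Z_j=\{x\in V_j:\bar Q(x)=0,\ \bar B(x,V_j)=0\}.
\]
If $p^{j+1}\mid n$ and all zeros of $\bar Q$ lie in $Z_j$, then $M_{j+1}$ is the preimage of $Z_j$. It is thus a lattice, and we continue. In this situation $\bar Q$ is anisotropic on $V_j/Z_j$, so $r_j=\dim V_j/Z_j\leq2$ by Chevalley's theorem. Otherwise we stop, and put $\sigma_p=j$.

Let $s=\prod_pp^{\sigma_p}$, a divisor of $n$. For $t\mid s$, let $L^{(t)}$ be the lattice $\{x\in L:t\mid Q(x)\}$ with the quadratic map $Q/t$. The step from $M_j$ to $M_{j+1}$ multiplies the determinant by $p^{2r_j-k}$, so
\begin{equation}\label{det}
\det L^{(t)}\leq Dt^{4-k}.
\end{equation}
We write
\[
K=L^{(s)},\qquad D'=\det K,\qquad n'=n/s.
\]
Every representation of $n$ by $L$ or by $L_p$ lies in $K$ or $K_p$, respectively. When $k=4$ we need more than (\ref{det}).

\begin{lemma}\label{critical}
Let $k=4$, and suppose that each $L_p$ has a primitive vector $x$ with $Q(x)\in\{0,n\}$. Then there is a squarefree divisor $P_0$ of $s$ such that $sD'\leq P_0D$, and $P_0\mid\delta_3(L^{(t)})$ for every $t\mid s$. In particular $P_0^2\mid D$.
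\end{lemma}

\begin{proof}
Fix $p\mid s$ and write $\sigma=\sigma_p$. The vector $x$ lies in $M_\sigma$, so $M_\sigma\not\subseteq pL_p$. If $j+2\leq\sigma$, the inclusion $pM_j\subseteq M_{j+2}$ is therefore strict, and so $r_j+r_{j+1}\leq3$.

The order of $D/D'$ at $p$ is $o=\sum_{j<\sigma}(4-2r_j)$. Each term is nonnegative, and two consecutive terms have sum at least $2$. Hence $o\geq\sigma-1$. Moreover $o\geq\sigma$, unless $\sigma$ is odd and $r_{\sigma-1}=2$. Let $P_0$ be the product of the primes $p\mid s$ with $o=\sigma-1$. Then $sD'\leq P_0D$.

Let $p\mid P_0$. We must show that for $0\leq j\leq\sigma$ the kernel of $\bar B$ on $V_j$ has dimension at least $2$. For $j<\sigma$ it contains $Z_j$, of dimension $4-r_j\geq2$. For $j=\sigma$ we use $B(M_{\sigma-1},M_\sigma)\subseteq p^\sigma\Z_p$. This shows that the kernel contains $pM_{\sigma-1}/pM_\sigma$, of dimension $r_{\sigma-1}=2$.
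\end{proof}

\subsection{Local densities}
In this subsection, densities refer to the lattice $K$, the map $Q/s$ and the integer $n'$. Put $\beta_p=\alpha_p(K_p)$ in the ordinary case and $\beta_p=\alpha_p(K_p\setminus pL_p)$ in the primitive case. Let
\[
\calM=\frac{(2\pi)^\kappa n'^{\,\kappa-1}}{\Gamma(\kappa)\sqrt{D'}}\prod_p\beta_p.
\]
For squarefree $d$ with $d^2\mid n$, put $s_d=s/(s,d^2)$ and $n_d=n/(d^2s_d)=n/\operatorname{lcm}(s,d^2)$. Thus $n_d$ is an integer and $n_d\leq n'$.

\begin{lemma}\label{sieve}
In the ordinary case, $\calM=r(\gen L,n)$ and $r(L,n)=\calM+E(K,n')$. In the primitive case,
\[
r^*(L,n)=\calM+\sum_{d^2\mid n}\mu(d)E(L^{(s_d)},n_d).
\]
\end{lemma}

\begin{proof}
In the ordinary case, $\calM=r(\gen K,n')$ by (\ref{siegel}), and $r(L,n)=r(K,n')$. The density of $n$ in $L_p$ is $p^{\sigma_p}[L_p:K_p]^{-1}\beta_p$, and $D'=D[L:K]^2s^{-k}$. So (\ref{siegel}) also gives $\calM=r(\gen L,n)$.

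In the primitive case, $r^*(L,n)=\sum_{d^2\mid n}\mu(d)r(K\cap dL,n')$, where $K\cap dL$ carries the map $Q/s$. Apply (\ref{siegel}) to these sublattices of $K$. Since $\alpha_p(K_p\cap pL_p)=0$ when $p^2\nmid n$, we get $\sum_{d^2\mid n}\mu(d)r(\gen(K\cap dL),n')=\calM$. Finally $K\cap dL=dL^{(s_d)}$ as sets, so $E(K\cap dL,n')=E(L^{(s_d)},n_d)$ by scaling.
\end{proof}

\begin{lemma}\label{density}
For every prime $p$, we have $\beta_p\gg1$ and $\beta_p\geq1-O(p^{-1})$. If $p\nmid2nD$, or if $k\geq6$ and $p\nmid2s\delta_{k-1}(L)$, then $\beta_p\geq1-O(p^{-2})$.
\end{lemma}

\begin{proof}
Let $\bar Q$ be the form induced by $Q/s$ on $V=K_p/pK_p$, and let $Z$ be its radical. In the primitive case let $U$ be the subspace $(K_p\cap pL_p)/pK_p$; in the ordinary case let $U=\emptyset$. By hypothesis there is $x_0\in K_p$ with $Q(x_0)=n$ and $\bar x_0\notin U$.

We claim that $\bar Q(x)=n'$ has a solution in $V$ outside $Z\cup U$. If $\bar x_0\notin Z$, take $\bar x_0$. Otherwise $p\mid n'$. Since the construction stopped at $\sigma_p$, the form $\bar Q$ then has a zero $x\notin Z$. Both $x$ and $x+\bar x_0$ are zeros outside $Z$, and they cannot both lie in $U$. This proves the claim.

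Let $p=2$. If $n'$ is even, the solution just found is nonsingular, and Hensel's lemma gives $\beta_2\geq2^{1-k}$. If $n'$ is odd, then $B(x_0,x_0)/s=2n'\notin4\Z_2$, and Hensel's lemma gives $\beta_2\geq\alpha_2(x_0+8K_2)\gg1$.

Let $p$ be odd. Each solution outside $Z\cup U$ is nonsingular and contributes $p^{1-k}$ to $\beta_p$. In particular $\beta_p\geq p^{1-k}$, so we may assume that $p$ is large. Let $r=\dim V/Z$. We use the classical counts for the number of nonzero solutions in $V/Z$, which we know to be positive. This number is $2$ if $r=1$, at least $p-1$ if $r=2$, and $p^{r-1}(1+O(p^{-1}))$ if $r\geq3$. It is $p^{r-1}(1+O(p^{-2}))$ if $r\geq5$, or if $r=4$ and $p\nmid n'$. This proves the last assertion, because $U\subseteq\{0\}$ when $p\nmid s$.

In general we have found at least $p^{k-1}(1-O(p^{-1}))$ solutions outside $Z$. Choose a hyperplane containing $U$. It contains at most $2p^{k-2}$ of these solutions, unless $\bar Q-n'$ vanishes identically on it. In that event $p\mid n'$ and $\bar Q=l_1l_2$, where $l_1,l_2$ are linear forms and $l_1$ defines the hyperplane. They are independent, since $\bar Q$ has a nonsingular zero. The $(p-1)p^{k-2}$ points with $l_2=0\neq l_1$ are then solutions outside $Z\cup U$. In either case $\beta_p\geq1-O(p^{-1})$.
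\end{proof}

\section{Proofs of theorems}

Let $L$ be the lattice $\Z^k$ with $Q=f$, and keep the notation of Section 5. Put
\[
\mathcal E=\sum_{d^2\mid n}\mu(d)^2\,|E(L^{(s_d)},n_d)|.
\]
The term $d=1$ is $|E(K,n')|$. By Lemma~\ref{sieve}, the number of representations of the required kind differs from $\calM$ by at most $\mathcal E$, in both the ordinary and the primitive case. So such a representation exists whenever $\mathcal E/\calM<1$.

\begin{proof}[Proof of Theorem~\ref{T1}]
We may assume that $n\geq D$. First let $k=5$. Lemma~\ref{density} gives $\prod_p\beta_p\gg n^{-\ep}$, and Proposition~\ref{cusp} gives $\mathcal E\ll n^\ep n'$. By (\ref{det}) we have $D'\leq D/s$. Hence
\[
\mathcal E/\calM\ll n^\ep(D'/n')^{1/2}\leq n^\ep(D/n)^{1/2},
\]
which proves the theorem in this case.

Now let $k\geq6$. Let $P_1$ be the product of the primes that divide $\delta_{k-1}(L)$ but not $s$. Lemma~\ref{density} gives $\prod_p\beta_p\gg(sP_1)^{-\ep}$. At primes not dividing $s$, each $L^{(t)}$ is $L$ scaled by a unit, so $P_1\mid\delta_{k-1}(L^{(t)})$ for all $t\mid s$. In particular, by (\ref{det}),
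\[
P_1\leq D'\leq D/s^2\leq n'.
\]
If $d_0$ is the part of $d$ prime to $s$, then $n_d\leq n'/d_0^2$. Each $d_0$ arises from at most $\tau(s)$ squarefree $d$. So Proposition~\ref{cusp} gives
\[
\mathcal E\ll\tau(s)\sum_{d_0\geq1}\Bigl(P_1^{-1/4}(n'/d_0^2)^{\frac{k-3}2}+(n'/d_0^2)^{\frac{k-3}2-\frac15}\Bigr)\ll\tau(s)P_1^{-1/5}n'^{\,(k-3)/2}.
\]
Since $D'/n'\leq D/(sn)$, the choice $\ep=1/5$ yields
\begin{equation}\label{relative}
\mathcal E/\calM\ll(sP_1)^{1/5}\tau(s)P_1^{-1/5}s^{-1/2}(D/n)^{1/2}\ll(D/n)^{1/2}.
\end{equation}
This is less than $1$ once $n\geq C_kD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We use the primitive case for $i)$ and the ordinary case for $ii)$. In both, Lemma~\ref{critical} applies, and the number $P_0$ it provides divides $P$. Put
\[
Y=(DP_0)^{1/3},\qquad X=D^{5/3}P_0^{2/3}.
\]
As $P_0\leq D^{1/2}$, we have $Y\leq D^{1/2}$ and $X\leq D^2$.

Each $L^{(t)}$ has determinant at most $D$ and satisfies $\delta_4(L^{(t)})\leq D/P_0$. So the minimum of its dual is at least $P_0/(2D)$. Note that
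\[
Y^{1/2}\leq D^{1/4}\leq(YD/P_0)^{1/4}=D^{1/3}P_0^{-1/6}.
\]
Proposition~\ref{quaternary} therefore gives
\[
\mathcal E\ll(nD)^\ep\bigl(n'^{\,3/4}Y^{-1/4}+n'^{\,1/2}D^{1/3}P_0^{-1/6}\bigr),
\]
while $\calM\gg(nD)^{-\ep}n'D'^{-1/2}$ by Lemma~\ref{density}. Using $D'\leq D$ and $D'/n'=sD'/n\leq P_0D/n$, we obtain
\[
\mathcal E/\calM\ll(nD)^\ep\bigl((X/n)^{1/4}+(X/n)^{1/2}\bigr).
\]
After adjusting $\ep$, this is less than $1$ for $n\geq C_\ep XD^\ep$. The threshold $D^{2+\ep}$ follows from $P^2\mid D$.
\end{proof}

\begin{remark}
If $k=4$ and $D$ is squarefree, then $s=1$. If in addition $m^\#\geq D^{-1/2}$, then taking $Y=D^{1/2}$ in Proposition~\ref{quaternary} lowers the threshold to $D^{3/2+\ep}$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T3}]
The first assertion follows from (\ref{inner}) and Proposition~\ref{cusp} with $Y=\sqrt3/2$. In the second, both sides vanish if $n$ is not locally represented. Otherwise it follows from Lemma~\ref{sieve} and (\ref{relative}) in the ordinary case.
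\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
By \cite[Theorem 1.2]{EG}, the form $f$ primitively represents all sufficiently large integers. For each prime $p$ and each $n\geq1$, the set $n(\Z_p^\times)^2$ contains arbitrarily large integers. So every $n\geq1$ is locally primitively represented by $f$, and Theorem~\ref{T1} applies.
\end{proof}

\end{document}
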